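\documentclass{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\err}{\operatorname{err}}
\newcommand{\dis}{\operatorname{dis}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\core}{\operatorname{core}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\Mx}{\mathsf{M}}
\newcommand{\Av}{\mathsf{A}}
\newcommand{\tn}[1]{[\![#1]\!]_q}

\title{Constant-Factor Tree Fitting in Near-Linear Time\\ and in the Streaming Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Ultrametric Fitting problem, the input is a table $D$ of distances between $n$ objects, and the task is to find an ultrametric $U$ with the smallest total error $\sum_{u,v}|U(u,v)-D(u,v)|$. The known constant-factor approximations solve a large linear program. For combinatorial and for streaming algorithms, the known ratios grow with $n$ or with the number or spread of the distances. We give a combinatorial $O(1)$-approximation that reads the table once, in any order, and uses $\tilde O(n)$ space and $\tilde O(n^2)$ time, which is near-linear in the input size. With a second pass, the same bounds hold for fitting general tree metrics. Our analysis is local: for all $q\ge1$ at once, the ultrametric we find is an $O(q^5)$-approximation for the $\ell_q$ norm of the vector of errors at individual objects.
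\end{abstract}

\section{Introduction}

Reconstructing a tree from measured distances is a basic problem in phylogenetics and hierarchical clustering. Cavalli-Sforza and Edwards~\cite{CE} posed it as an optimization problem in 1967, and Farris~\cite{Far} proposed minimizing the total error. The target is either a \emph{tree metric}, given by path lengths in a weighted tree that contains the objects, or an \emph{ultrametric}, which satisfies $U(u,w)\le\max(U(u,v),U(v,w))$. Both versions are NP-hard~\cite{Day} and APX-hard~\cite{CDKPT}.

Ailon and Charikar~\cite{AC} obtained an $O(\log n\log\log n)$-approximation by rounding a linear program (LP). Cohen-Addad, Das, Kipouridis, Parotsidis, and Thorup~\cite{CDKPT} gave the first constant factor. An, Kao, Lee, and Lee~\cite{AKLL} lowered it to $25.79$ for ultrametrics. All three algorithms solve an LP with a constraint for every triple of objects and every distinct distance, so up to $\Theta(n^5)$ constraints.

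Much less is known without this LP. Harb, Kannan, and McGregor~\cite{HKM} achieve ratio $O(n)$. The pivot algorithm of~\cite{AC} has ratio $\ell+2$ for $\ell$ distinct distances. Yim and Gilbert~\cite{YG} give a fast algorithm whose error is bounded by the total violation over all triples, a quantity that can be $\Omega(n)$ times the optimum. Carmel, Das, Kipouridis, and Pipis~\cite{CDKP} began the study of the problem in the semi-streaming model, where only $\tilde O(n)$ space is available. They obtain constant factors for the maximum error and, building on~\cite{CFLM}, for the number of changed entries. For the total error their ratio is $O(\Delta/\delta)$, where $\Delta$ and $\delta$ are the largest and smallest gaps between input distances.

The case of two distinct distances is Correlation Clustering. There, constant factors are known in linear time~\cite{ACN} and in one pass~\cite{AW}. To our knowledge, both questions have remained open for the general problem.

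\begin{definition}[Ultrametric and Tree Fitting]
The input is a set $V$ of $n$ vertices and a symmetric function $D\ge0$ on $V\times V$ with $D(v,v)=0$. For a candidate $U$, let $\err_v(U)=\sum_u|U(u,v)-D(u,v)|$. The goal is to find an ultrametric, or a tree metric, that minimizes the total error $\frac12\|\err(U)\|_1$. Distinct vertices may be placed at distance zero.
\end{definition}

Following Puleo and Milenkovic~\cite{PM}, we also consider the \emph{local objective} $\|\err(U)\|_q$, which for large $q$ emphasizes the vertices that are fitted worst. It is different from the entrywise $\ell_q$ norm of $U-D$.

\begin{definition}[Streaming model]
The triples $(u,v,D(u,v))$ arrive once per pass, in an arbitrary order that does not depend on the random choices of the algorithm. Space is counted in words and includes all computation after the stream ends. Arithmetic on words takes unit time.
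\end{definition}

\paragraph{Our Contributions.}
We answer both questions with one algorithm.

\begin{theorem}\label{thm:main}
There is a randomized one-pass algorithm that uses $O(n\log^4n)$ space and $\tilde O(n^2)$ time and, with high probability, returns an $O(1)$-approximation for Ultrametric Fitting. Moreover, its output $U$ then satisfies
$$\|\err(U)\|_q\le O(q^5)\cdot\|\err(U^*)\|_q$$
for every $q\in[1,\infty)$ and every ultrametric $U^*$.
\end{theorem}

The constant is absolute, and the algorithm does not depend on $q$. We have not optimized the constant, and it is much larger than that of~\cite{AKLL}. The gain is in time and space.

\begin{corollary}\label{cor:tree}
There is a randomized two-pass algorithm that uses $\tilde O(n)$ space and $\tilde O(n^2)$ time and, with high probability, returns an $O(1)$-approximation for Tree Fitting.
\end{corollary}

Our method also handles Hierarchical Correlation Clustering~\cite{CDKPT,AKLL}. Here we are given $\ell$ arbitrary graphs on $V$, each with a weight. We seek $\ell$ partitions, each refining the next, that minimize the weighted number of pairs on which a partition disagrees with its graph.

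\begin{corollary}\label{cor:hcc}
Hierarchical Correlation Clustering has a combinatorial algorithm that runs in time $O(n^2\ell\log(n\ell)+n\ell^2)$ and returns an $O(1)$-approximation with high probability.
\end{corollary}

\noindent\textbf{Organization of the paper.}
Section~\ref{sec:levels} restates the problem in terms of partitions. Section~\ref{sec:technique} presents our main tool, which turns a sequence of partitions into a hierarchy. Section~\ref{sec:fitting} derives Theorem~\ref{thm:main} and Corollary~\ref{cor:hcc}. Section~\ref{sec:overview} describes the tool, and Sections~\ref{sec:merge} and~\ref{sec:select} analyze it. Section~\ref{sec:sketch} contains the streaming step. The appendices prove a maximal inequality and Corollary~\ref{cor:tree}.

\section{Levels and Hierarchies}\label{sec:levels}

We write $X\lesssim Y$ if $X\le cY$ for an absolute constant $c$. For a graph $G$ on $V$, let $G(v)$ be the set consisting of $v$ and its neighbors. We view a partition $P$ as a disjoint union of cliques, so $P(v)$ is the cluster of $v$.

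A \emph{sequence} $\mathcal G=(G_t)$ assigns a graph to each \emph{level} $t\in[0,T)$ and is constant on each of finitely many intervals $[s,s')$ that cover $[0,T)$. A \emph{hierarchy} is a sequence of partitions in which $P_s$ refines $P_t$ whenever $s\le t$. For two sequences, define
$$\dis_v(\mathcal G,\mathcal G')=\int_0^T|G_t(v)\sd G'_t(v)|\,dt.$$
For each $v$, this quantity obeys the triangle inequality.

Given $D$, let $T$ be its largest entry and let $G_t(v)=\{u:D(u,v)\le t\}$. Truncating an ultrametric at $T$ increases no error, so we only consider ultrametrics $U\le T$. These correspond to hierarchies $\mathcal P$ through $P_t(v)=\{u:U(u,v)\le t\}$. A pair $u,v$ is treated differently by $P_t$ and $G_t$ on a set of levels of length $|U(u,v)-D(u,v)|$. Hence
\begin{equation}\label{eq:levels}
\err(U)=\dis(\mathcal P,\mathcal G).
\end{equation}

Our per-vertex bounds use two operators on functions $f:V\to\mathbb R_{\ge0}$. For a partition $P$, let $\Av_Pf(v)$ be the mean of $f$ over $P(v)$. The \emph{blocks} of a hierarchy $\mathcal P$ are its clusters at all levels, together with the singletons. Let $\Mx_{\mathcal P}f(v)$ be the largest $\lambda$ such that some block $Z\ni v$ has at least $|Z|/5$ vertices $u$ with $f(u)\ge\lambda$. Note that $\Mx_{\mathcal P}f\ge f$.

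For a piecewise constant family $(f_t)$ of such functions, put $\tn{f_t}=\|\int_0^Tf_t\,dt\|_q$. The next lemma is a form of classical inequalities of Doob~\cite{Doob} and of Fefferman and Stein~\cite{FS}. We prove it in Appendix~\ref{app:max}.

\begin{lemma}\label{lem:max}
For every hierarchy $\mathcal P$ and every $q\in[1,\infty)$,
$$\tn{\Av_{P_t}f_t}\le q\,\tn{f_t}\qquad\text{and}\qquad\tn{\Mx_{\mathcal P}f_t}\le5q\,\tn{f_t}.$$
\end{lemma}

\section{A New Technique for Building Hierarchies}\label{sec:technique}

We store a sequence of partitions $\mathcal Q$ by giving each vertex a label, so that the clusters are the label classes. The description lists the $n$ labels at level $0$ and every later change of one vertex's label, ordered by level. Its \emph{size} is the length of this list. A \emph{breakpoint} is a level that occurs in the list. The partitions need not be nested.

\begin{theorem}\label{thm:hier}
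Given a sequence of partitions $\mathcal Q$ with a description of size $S$, a deterministic algorithm finds, in $O(S^2)$ time and $O(S)$ space, a hierarchy $\mathcal P$ with the following property. For every hierarchy $\mathcal P^*$ and every $q\in[1,\infty)$,
$$\|\dis(\mathcal P,\mathcal Q)\|_q\lesssim q^4\,\|\dis(\mathcal P^*,\mathcal Q)\|_q.$$
\end{theorem}

For $q=1$, this is the Hierarchical Cluster Agreement problem of~\cite{CDKPT}, which is the step where that paper needs its LP. The difficulty is that distant levels conflict.

For example, take two groups of $n/2$ vertices, with distance $1+\gamma$ inside a group and $2+\gamma$ across. Now reset $D(u,v)=1$ for one pair $u,v$ from different groups. Separating this pair costs $1+\gamma$. Giving it distance $1$ costs $\Theta(n)$. The usual linkage methods always join $u$ and $v$ first, and so lose a factor $\Omega(n)$ when $\gamma=1$. Always respecting the two groups loses the same factor when $\gamma=n^2$.

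Our way of resolving such conflicts resembles the approach that Jafarov, Kalhan, Makarychev, and Makarychev~\cite{JKMM} developed for partitioning a single metric space. They bound the loss at each vertex separately, charging it to the pairs between that vertex and a cluster grown around a large core. They first determine the radii at which these per-vertex bounds hold, prove that the other radii have small measure, and cut only at the good ones.

In our setting, levels take the place of radii. Each vertex compares itself with the core of its cluster, and discards the levels at which staying with that core would be too expensive later. We show that the optimum pays for the discarded levels, and we merge clusters using only the others. Unlike in~\cite{JKMM}, each vertex has its own set of good levels. The global optimization therefore splits into $n$ independent problems, none of which needs an LP. We use the per-vertex style of bounds from~\cite{JKMM}, but not their partitioning theorem.

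\section{Tree Fitting via Hierarchy Building}\label{sec:fitting}

As in~\cite{CDKPT}, we first cluster every level on its own and then make the partitions nested. There may be $\Theta(n^2)$ different graphs $G_t$. The following theorem, proved in Section~\ref{sec:sketch}, clusters all of them with a short description.

\begin{theorem}\label{thm:sketch}
In one pass, $O(n\log^4n)$ space, and $\tilde O(n^2)$ time, one can compute a sequence of partitions $\mathcal Q$ that has the following properties with high probability.
\begin{itemize}
\item[(a)] Its description has size $O(n\log^4n)$.
\item[(b)] For every level $t$, partition $P^*$, and vertex $v$,
$$|Q_t(v)\sd P^*(v)|\lesssim a(v)+\Av_{P^*}a(v),\qquad\text{where }a(u)=|G_t(u)\sd P^*(u)|.$$
\end{itemize}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute $\mathcal Q$ by Theorem~\ref{thm:sketch}, and then $\mathcal P$ by Theorem~\ref{thm:hier}. Return the ultrametric $U$ of $\mathcal P$, stored as a tree. The time and space bounds follow from (a).

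Let $\mathcal P^*$ be the hierarchy of an ultrametric $U^*\le T$. Apply (b) with $P^*=P^*_t$ at each level and integrate. By Lemma~\ref{lem:max},
$$\|\dis(\mathcal P^*,\mathcal Q)\|_q\lesssim q\,\|\dis(\mathcal P^*,\mathcal G)\|_q.$$
The triangle inequality and Theorem~\ref{thm:hier} now give
$$\|\dis(\mathcal P,\mathcal G)\|_q\le\|\dis(\mathcal P,\mathcal Q)\|_q+\|\dis(\mathcal Q,\mathcal P^*)\|_q+\|\dis(\mathcal P^*,\mathcal G)\|_q\lesssim q^5\,\|\dis(\mathcal P^*,\mathcal G)\|_q.$$
By~\eqref{eq:levels}, this is the claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hcc}]
Place the $\ell$ graphs on consecutive intervals whose lengths are their weights. The proof of Theorem~\ref{thm:sketch}(b) works for any single graph. With $k=O(\log(n\ell))$ in Section~\ref{sec:sketch}, it clusters each graph in $O(n^2k)$ time and succeeds on all of them with high probability. Use new labels for each graph and continue as above with $q=1$. The output changes only at endpoints of the intervals. The second step takes $O(n\ell^2)$ time, as shown at the end of Section~\ref{sec:merge}.
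\end{proof}

\section{Overview of the Hierarchy Building Scheme}\label{sec:overview}

The scheme has three steps. We group the slowly changing clusters of $\mathcal Q$ around fixed cores, let each vertex select its levels, and merge blocks from the bottom up.

\subsection{Cores and Visits}

Divide the levels at which a label is in use into \emph{epochs}. An epoch starts at a breakpoint $s$, and its \emph{core} $C$ is the cluster that has this label at level $s$. From then on, count each time a vertex gains or loses the label. The epoch ends just before the first breakpoint at which the count exceeds $|C|/10$. If the label is still in use there, a new epoch starts. Throughout an epoch, its cluster $K$ satisfies
\begin{equation}\label{eq:epoch}
|K\sd C|\le|C|/10.
\end{equation}
A \emph{visit} of a vertex $v$ is a maximal interval $J$ of levels during which $v$ lies in the cluster of one epoch. The visits of $v$ partition $[0,T)$.

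We next record where a core goes at later levels.

\begin{definition}
The \emph{target} $L_t(C)$ of a core $C$ at level $t$ is the cluster of $Q_t$ that contains more than half of $C$. If there is no such cluster, the target is a formal symbol $\bot_C$, and we set $|\bot_C|=|C|$. For two clusters or symbols, let $\rho(L,L')=0$ if $L=L'$, and let $\rho(L,L')=\max(|L|,|L'|)$ otherwise.
\end{definition}

We always have $|L_t(C)|\ge|C|/2$. Also, $\rho$ is an ultrametric:
\begin{equation}\label{eq:ultra}
\rho(L,L'')\le\max\big(\rho(L,L'),\rho(L',L'')\big).
\end{equation}
Indeed, if $L\ne L''$, then each of $L$ and $L''$ appears in a nonzero term on the right.

\subsection{Selecting the Levels of a Single Vertex}

Let $J=[s,s')$ be a visit of $v$, with core $C$. Its \emph{value} and its \emph{demand} are
$$\val(J)=\int_J|Q_t(v)|\,dt,\qquad x_J(t)=\begin{cases}\rho\big(Q_t(v),L_t(C)\big)&\text{if }t\ge s,\\0&\text{if }t<s.\end{cases}$$
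By~\eqref{eq:epoch}, the demand also vanishes on $J$ itself. The value is what $v$ loses by ignoring the visit. The demand estimates what $v$ loses at level $t$ by staying with $C$. If $v$ keeps a set $I$ of its visits and drops the others, we charge it
$$F_v(I)=\sum_{J\notin I}\val(J)+\int_0^T\max_{J\in I}x_J(t)\,dt,$$
where an empty maximum is zero. Algorithm~\ref{alg:select} chooses $I$ by a primal-dual rule in the style of Bar-Yehuda and Even~\cite{BE}.

\begin{algorithm}[ht]
\caption{Level Select (for a vertex $v$)}\label{alg:select}
\begin{algorithmic}
\STATE Let $y(t)=0$ for all $t$. The function $y$ is kept constant between breakpoints.
\FOR{each visit $J$ of $v$}
\IF{$\int\max(x_J-y,0)\,dt\le\val(J)$}
\STATE Keep $J$, and replace $y$ by $\max(y,x_J)$.
\ELSE
\STATE Drop $J$. Raise $y$, never above $\max(y,x_J)$, until $\int y\,dt$ has grown by exactly $\val(J)$.
\ENDIF
\ENDFOR
\STATE Output the set $I_v$ of kept visits.
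\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:select}
Let $\mathcal P^*$ be any hierarchy, and let $e_t(u)=|Q_t(u)\sd P^*_t(u)|$. For every vertex $v$,
$$F_v(I_v)\le30\int_0^T\Mx_{\mathcal P^*}e_t(v)\,dt.$$
\end{theorem}

\subsection{Merging Blocks}

For a cluster $K$ of $Q_t$, let $K^\circ$ be the set of vertices in $K$ whose visit at level $t$ is kept. A block $B$ \emph{qualifies} for $K$ if $|B\cap K^\circ|\ge\frac23|B|$. At a given level, a block qualifies for at most one cluster. Algorithm~\ref{alg:merge} builds the hierarchy. Bottom-up merging under a majority condition also appears in~\cite{AKLL,YG}. In~\cite{CDKPT,AKLL}, the merging is guided by an LP solution, which we replace by the sets $I_v$.

\begin{algorithm}[ht]
\caption{Hierarchy Building Scheme}\label{alg:merge}
\begin{algorithmic}
\STATE Compute the epochs and visits. Run Level Select for every vertex.
\STATE Start with the partition into singletons.
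\FOR{each breakpoint $s$, in increasing order}
\STATE For each cluster $K$ of $Q_s$, merge all current blocks that qualify for $K$ into one block.
\STATE Let $P_t$ be the resulting partition, for $t$ from $s$ up to the next breakpoint (or $T$).
\ENDFOR
\end{algorithmic}
\end{algorithm}

\section{Proof of Theorem~\ref{thm:hier}}\label{sec:merge}

In this section we assume Theorem~\ref{thm:select}. Fix $\mathcal P^*$ and define $e_t$ as in that theorem. Let
$$z_t(v)=\max_{J\in I_v}x_J(t)+|Q_t(v)|\cdot\mathbf 1\{\text{the visit of $v$ at level $t$ is dropped}\},$$
so that $\int z_t(v)\,dt=F_v(I_v)$. Let $m_t=\Mx_{\mathcal P}z_t$, where $\mathcal P$ is the output of Algorithm~\ref{alg:merge}.

We fix a level $t$ and write $z,m,e$ for $z_t,m_t,e_t$. Each block that exists at or before level $t$ receives a target $L(B)$. For a singleton, $L(\{v\})=Q_t(v)$. Any other such block was created at a level $s\le t$ by merging blocks that qualified for a cluster $K$ of $Q_s$. If $C$ is the core of the epoch of $K$, we set $L(B)=L_t(C)$.

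\begin{claim}\label{cl:target}
Every such block $B$ satisfies $|B|\le4|L(B)|$. Moreover, $\rho(Q_t(v),L(B))\le m(v)$ for all $v\in B$.
\end{claim}

\begin{proof}
Both statements are clear for singletons. Let $B$, $s$, $K$, and $C$ be as above. Since $|B\cap K^\circ|\ge\frac23|B|$, we get from~\eqref{eq:epoch} that
$$|B|\le1.5|K|\le1.65|C|\le4|L(B)|.$$
Every $u\in K^\circ$ has a kept visit with core $C$ that starts at or before $s$. Therefore
\begin{equation}\label{eq:kept}
\rho(Q_t(u),L(B))\le z(u)\qquad\text{for all }u\in K^\circ.
\end{equation}

Let $B'$ be one of the blocks merged into $B$. Inequality~\eqref{eq:kept} holds for at least two thirds of $B'$. The inequality $\rho(Q_t(u),L(B'))\le z(u)$ also holds for at least two thirds of $B'$. This is trivial if $B'$ is a singleton, and otherwise it is~\eqref{eq:kept} for the creation of $B'$.

At least a third of the vertices $u\in B'$ satisfy both inequalities. For them,~\eqref{eq:ultra} gives $z(u)\ge\rho(L(B'),L(B))$. By the definition of $\Mx_{\mathcal P}$, every $v\in B'$ then has $m(v)\ge\rho(L(B'),L(B))$. By induction, $m(v)\ge\rho(Q_t(v),L(B'))$ as well. Another use of~\eqref{eq:ultra} finishes the proof.
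\end{proof}

Because $\rho$ is an ultrametric, no loss accumulates along a chain of merges. This is why the ratio does not depend on the depth of the hierarchy.

\begin{lemma}\label{lem:local}
For every vertex $v$,
$$|P_t(v)\sd Q_t(v)|\le4m(v)+4\Av_{P_t}m(v)+\Mx_{\mathcal P}m(v)+e(v)+2\Av_{P^*_t}\Mx_{\mathcal P}m(v).$$
\end{lemma}

\begin{proof}
Let $B=P_t(v)$ and $K=Q_t(v)$. We first bound $|B\setminus K|$ using Claim~\ref{cl:target}. If $K\ne L(B)$, then $|B|\le4|L(B)|\le4m(v)$. If $K=L(B)$, then each $u\in B\setminus K$ has $m(u)\ge|L(B)|\ge|B|/4$. In that case $|B\setminus K|\le4\Av_{P_t}m(v)$.

We turn to $|K\setminus B|$. Let $s$ be the last breakpoint with $s\le t$. The sets $K$ and $K^\circ$ are the same at levels $s$ and $t$. Call $u\in K$ \emph{left out} if the block $B'$ that contained $u$ before the merging step at $s$ did not qualify for $K$. All other vertices of $K$ lie in a single cluster of $P_t$. We show that
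\begin{equation}\label{eq:left}
\Mx_{\mathcal P}m(u)\ge|K|\qquad\text{for every left-out }u\in K.
\end{equation}
If $L(B')\ne K$, then $m(u)\ge|K|$ by Claim~\ref{cl:target}. Suppose $L(B')=K$. More than a third of the vertices $w\in B'$ lie outside $K^\circ$. If such a vertex is not in $K$, then $m(w)\ge|K|$ by the claim. If it is in $K$, then its visit is dropped and $m(w)\ge z(w)\ge|K|$. This proves~\eqref{eq:left}.

If $v$ is left out, then $|K\setminus B|\le\Mx_{\mathcal P}m(v)$. If $e(v)\ge|K|$, then $|K\setminus B|\le e(v)$. In the remaining case, all vertices of $K\setminus B$ are left out, and the set $Z=P^*_t(v)$ has $|Z|\le2|K|$. At most $e(v)$ vertices of $K$ lie outside $Z$. By~\eqref{eq:left}, the number of left-out vertices of $K$ in $Z$ is at most
$$\frac1{|K|}\sum_{u\in Z}\Mx_{\mathcal P}m(u)\le2\Av_{P^*_t}\Mx_{\mathcal P}m(v).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hier}]
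By definition, $\tn{e_t}=\|\dis(\mathcal P^*,\mathcal Q)\|_q$. Theorem~\ref{thm:select} and Lemma~\ref{lem:max} give $\tn{z_t}\lesssim q\tn{e_t}$. Each term of Lemma~\ref{lem:local} other than $e$ arises from $z$ by applying at most three of the operators in Lemma~\ref{lem:max}. Hence $\|\dis(\mathcal P,\mathcal Q)\|_q\lesssim q^4\tn{e_t}$.

It remains to bound the resources. If an epoch with core $C$ ends with count $c>|C|/10$, the next core of that label has at most $|C|+c<11c$ vertices. When an unused label comes into use, its core consists of vertices that have just gained it. Each change involves at most two labels, so the cores have total size $O(S)$. Every visit of $v$ begins at a change of its label or at the start of an epoch whose core contains $v$. Thus there are $O(S)$ visits.

The value and demand of one visit can be computed in a single $O(S)$-time sweep over the description. During the sweep we maintain the size of each cluster and of its intersection with $C$. A label can acquire a majority of $C$ only when that intersection grows, so the target is easy to track. Updating $y$ also takes $O(S)$ time. We handle one vertex at a time and reuse the space. Finally, merging takes $O(n)$ time at each of at most $S$ breakpoints, and $n\le S$. The totals are $O(S^2)$ time and $O(S)$ space.
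\end{proof}

In Corollary~\ref{cor:hcc}, there are $\ell$ breakpoints and each epoch spans one interval. All targets of a core $C$ can be found in $O(|C|\ell)$ time. After that, each of the $n\ell$ visits takes $O(\ell)$ time. The total is $O(n\ell^2)$.

\section{Proof of Theorem~\ref{thm:select}}\label{sec:select}

\subsection{Level Select Is a 2-Approximation}

\begin{lemma}\label{lem:two}
For every set $I^*$ of visits of $v$, we have $F_v(I_v)\le2F_v(I^*)$.
\end{lemma}

\begin{proof}
Let $y$ be the final function in Algorithm~\ref{alg:select}. Each dropped visit added its value to $\int y$, and each kept visit has $x_J\le y$. So $F_v(I_v)\le2\int y$.

A visit $J\notin I^*$ added at most $\val(J)$ to $\int y$. At a fixed level $t$, the visits in $I^*$ raised $y(t)$ through non-overlapping subintervals of $[0,\max_{J\in I^*}x_J(t)]$. So $\int y\le F_v(I^*)$.
\end{proof}

\subsection{A Good Set of Visits Exists}

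Let $I^*$ consist of the visits of $v$ that contain some level $s$ with $e_s(v)\le|Q_s(v)|/10$. On every other visit we have $|Q_t(v)|<10e_t(v)$ throughout. Hence
\begin{equation}\label{eq:dropped}
\sum_{J\notin I^*}\val(J)\le10\int_0^Te_t(v)\,dt.
\end{equation}

\begin{lemma}\label{lem:demand}
For every $J\in I^*$ and every level $t$, we have $x_J(t)\le4e_t(v)+\Mx_{\mathcal P^*}e_t(v)$.
\end{lemma}

\begin{proof}
Let $C$ be the core of $J$. Choose $s\in J$ as in the definition of $I^*$, and let $Z=P^*_s(v)$. By~\eqref{eq:epoch},
$$|Z\sd C|\le|Q_s(v)|/10+|C|/10\le|C|/4.$$
Assume $x_J(t)>0$. Then $t$ lies above $J$, so $Z\subseteq P^*_t(v)$. Also $Q_t(v)\ne L_t(C)$, so $Q_t(v)$ contains at most half of $C$.

If $L_t(C)$ is a cluster, let $W=C\cap Z\cap L_t(C)$. Otherwise, let $W=(C\cap Z)\setminus Q_t(v)$. In both cases $W$ is disjoint from $Q_t(v)$, and
$$|W|\ge|C|/2-|C|/4=|C|/4\ge|Z|/5.$$
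Since $W\subseteq P^*_t(v)\setminus Q_t(v)$, we get $|C|\le4e_t(v)$. Each $u\in W$ shares its cluster with $v$ in $P^*_t$ but not in $Q_t$. Therefore
$$|Q_t(u)|+|Q_t(v)|=|Q_t(u)\sd Q_t(v)|\le e_t(u)+e_t(v).$$
The size of $L_t(C)$ is either $|Q_t(u)|$ or $|C|$. So $x_J(t)\le4e_t(v)+e_t(u)$ for all $u\in W$. The set $W$ contains at least a fifth of the block $Z\ni v$, and thus $\min_{u\in W}e_t(u)\le\Mx_{\mathcal P^*}e_t(v)$.
\end{proof}

Since $e_t\le\Mx_{\mathcal P^*}e_t$, inequality~\eqref{eq:dropped} and Lemma~\ref{lem:demand} give $F_v(I^*)\le15\int\Mx_{\mathcal P^*}e_t(v)\,dt$. Theorem~\ref{thm:select} now follows from Lemma~\ref{lem:two}.

\section{Proof of Theorem~\ref{thm:sketch}}\label{sec:sketch}

This step adapts known tools. We group vertices with similar neighborhoods, as in~\cite{CLMNPT,AW,CDKP}. We measure similarity by the Jaccard distance, which Davies, Moseley, and Newman~\cite{DMN} used for local objectives. We estimate it by min-wise hashing~\cite{Bro}, at all levels at once, using Cohen's least-element lists~\cite{Coh}. What we need in addition is a short description together with the per-vertex bound (b).

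\subsection{The Sketch}

Draw $k=\Theta(\log n)$ independent random orderings $\pi_1,\dots,\pi_k$ of $V$. Let $h_i(v,t)$ be the first vertex of $G_t(v)$ in $\pi_i$. The \emph{signature} of $v$ at level $t$ is $(h_1(v,t),\dots,h_k(v,t))$.

For each $v$ and $i$, we keep a list of pairs $(w,D(v,w))$, starting with $(v,0)$ and inserting entries as they arrive. We discard $w$ whenever the list has a vertex $w'$ that precedes $w$ in $\pi_i$ and satisfies $D(v,w')\le D(v,w)$. The final list determines $h_i(v,t)$ for all $t$.

Fix a prefix of the stream and sort the vertices seen for $v$ by distance. Each listed vertex precedes, in $\pi_i$, all vertices before it in this sorted order. The number of such records is a sum of independent indicators with means $1,\frac12,\frac13,\dots$. By Chernoff's bound and a union bound, all lists have length $O(\log n)$ at all times, with high probability. The pass therefore uses $O(n\log^2n)$ space and $\tilde O(n^2)$ time.

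Now fix a level and drop it from the notation. Let $n_v=|G(v)|$, and let
$$d(u,v)=\frac{|G(u)\sd G(v)|}{|G(u)\cup G(v)|},\qquad\tilde d(u,v)=\frac1k\,|\{i:h_i(u)\ne h_i(v)\}|.$$
Then $d=\mathbf E\,\tilde d$, and both functions obey the triangle inequality. Also, $h_i(v)$ is uniform in $G(v)$. There are at most $n^2$ different graphs $G_t$. By Hoeffding's inequality, with high probability the following hold at every level.
\begin{itemize}
\item For all $u$ and $v$, we have $|\tilde d(u,v)-d(u,v)|\le0.01$.
\item For all $v$ and $\theta\in\{0.05,0.07\}$, the fraction of indices $i$ with $d(v,h_i(v))\le\theta$ is within $0.01$ of the fraction of $u\in G(v)$ with $d(v,u)\le\theta$.
\end{itemize}
We assume these events from now on.

\subsection{Clustering a Single Level}

Call $v$ \emph{tight} if $\tilde d(v,h_i(v))\le0.06$ for at least $0.85k$ indices $i$. Let $\core(v)=\{u\in G(v):d(u,v)\le0.07\}$. The events above imply:
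\begin{itemize}
\item[(i)] If $v$ is tight, then $|\core(v)|\ge0.8n_v$.
\item[(ii)] If at least $0.9n_v$ vertices $u\in G(v)$ have $d(u,v)\le0.05$, then $v$ is tight.
\end{itemize}
For tight vertices, write $u\approx v$ if $\tilde d(u,v)\le0.2$.

\begin{claim}\label{cl:equiv}
If $u$ and $v$ are tight and $\tilde d(u,v)\le0.4$, then $d(u,v)\le0.14$. Consequently, $\approx$ is an equivalence relation.
\end{claim}

\begin{proof}
Let $Y=G(u)\cup G(v)$. Then $|G(u)\cap G(v)|\ge0.59|Y|$. By (i), at most $0.4|Y|$ of the common neighbors lie outside $\core(u)\cap\core(v)$. So these two sets intersect, and $d(u,v)\le0.14$. In particular $\tilde d(u,v)\le0.15$, which gives transitivity.
\end{proof}

The partition $Q$ consists of the classes of $\approx$ and a singleton for each vertex that is not tight. By the claim, every $u\in Q(v)$ satisfies
\begin{equation}\label{eq:close}
|G(v)\setminus G(u)|\le\frac{0.14}{0.86}\,n_v\le0.17n_v.
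\end{equation}

We also have $|Q(v)|\le2n_v$. To see this, let $v$ be tight and count the pairs $(u,w)$ with $u\in Q(v)$ and $w\in G(u)\cap\core(v)$. By (i) and~\eqref{eq:close}, each $u$ is in at least $0.63n_v$ pairs. Each $w\in\core(v)$ is in at most $n_w\le n_v/0.93$ pairs, and there are at most $n_v$ such $w$. Hence $|Q(v)|\le n_v/(0.63\cdot0.93)\le2n_v$.

\begin{proof}[Proof of Theorem~\ref{thm:sketch}(b)]
Let $Z=P^*(v)$ and $\bar a=\Av_{P^*}a(v)$. Call $u\in Z$ \emph{good} if $a(u)\le|Z|/100$. The number $b$ of other vertices in $Z$ is at most $100\bar a$. We always have
$$|Q(v)\sd Z|\le2n_v+|Z|\le3|Z|+2a(v).$$
If $v$ is not good, or if $b>|Z|/20$, then $|Z|\lesssim a(v)+\bar a$ and we are done.

Otherwise, any two good vertices are within $d$-distance $0.02/0.99<0.05$. A good vertex $u$ has $n_u\le1.01|Z|$, and $G(u)$ contains at least $0.94|Z|$ good vertices. By (ii), all good vertices are tight, and they lie in one class. Thus $|Z\setminus Q(v)|\le b$.

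Now let $u\in Q(v)\setminus Z$. By~\eqref{eq:close}, $u$ is adjacent to at least $0.99|Z|-0.17n_v\ge0.8|Z|$ vertices $w\in Z$. Each of these edges is counted in $a(w)$. Hence $|Q(v)\setminus Z|\le1.25\bar a$.
\end{proof}

\subsection{Describing All Levels}

\begin{proof}[Proof of Theorem~\ref{thm:sketch}(a) and the resource bounds]
The signature of a vertex changes at $O(\log^2n)$ levels, and its lists mention $O(\log^2n)$ vertices. Call $t$ an \emph{event} for $v$ if $t=0$ or if some vertex on the lists of $v$, possibly $v$ itself, changes its signature at $t$. Each vertex has $O(\log^4n)$ events. Its signature and its tightness change only at these events.

We sweep through the events in increasing order and maintain the current signatures. At level $t$, we first remove the labels of all vertices that have an event there. The relation $\approx$ among the other vertices is unchanged, so their labels remain correct.

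We then reinsert the removed vertices one at a time. A tight vertex takes the label of an equivalent labeled vertex if there is one. In all other cases the vertex takes a new label. Each insertion takes $\tilde O(n)$ time. In total there are $O(n\log^4n)$ label changes, computed in $O(n\log^4n)$ space and $\tilde O(n^2)$ time.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:max}}\label{app:max}

Let $q'$ be the conjugate exponent of $q$, and let $g\ge0$ satisfy $\|g\|_{q'}=1$. Let $g^*(v)$ be the largest mean of $g$ over a block containing $v$. Any two blocks are nested or disjoint, so these means are values of a martingale with final value $g$. Doob's maximal inequality~\cite{Doob} gives $\|g^*\|_{q'}\le q\|g\|_{q'}=q$. For $q=1$, this is just $\|g^*\|_\infty\le\|g\|_\infty$.

For any $f\ge0$, we have $\langle\Av_{P_t}f,g\rangle=\langle f,\Av_{P_t}g\rangle\le\langle f,g^*\rangle$. Next, for $\lambda>0$, the set $\{\Mx_{\mathcal P}f\ge\lambda\}$ is the disjoint union of the maximal blocks $Z$ in which at least $|Z|/5$ vertices have $f\ge\lambda$. On each such block, $g^*$ is at least the mean of $g$. Therefore
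$$\sum_{u\in Z}g(u)\le5\sum_{u\in Z:\,f(u)\ge\lambda}g^*(u).$$
Summing over these blocks and integrating over $\lambda$ gives $\langle\Mx_{\mathcal P}f,g\rangle\le5\langle f,g^*\rangle$.

Apply the two inequalities to $f_t$ and integrate over $t$. By H\"older's inequality, $\langle\int f_t\,dt,g^*\rangle\le q\tn{f_t}$. Taking the supremum over $g$ proves the lemma.\qed

\section{Tree Metrics}\label{app:tree}

We prove Corollary~\ref{cor:tree} using the reduction of Agarwala et al.~\cite{ABFPT}, which was refined in~\cite{CDKPT}. We give the details because we cannot afford to try every root.

\paragraph{Construction.}
Choose a uniformly random root $o\in V$. In the first pass, store $r(v)=D(o,v)$ for all $v$, and let $H=\max_vr(v)$. On pairs of distinct vertices in $V\setminus\{o\}$, define
$$g(u,v)=\tfrac12\big(r(u)+r(v)-D(u,v)\big).$$
For a function $\sigma$ on these pairs, let $\bar\sigma(u,v)$ be the point of $[0,\min(r(u),r(v))]$ nearest to $\sigma(u,v)$.

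Call $\sigma$ \emph{tree-like} if $\sigma(u,w)\ge\min(\sigma(u,v),\sigma(v,w))$ for all distinct $u,v,w$. This property survives a maximum with a constant and a minimum with another tree-like function. So if $\sigma$ is tree-like, then so is $\bar\sigma$.

Suppose $\sigma=\bar\sigma$ is tree-like. Take a path of length $r(v)$ from $o$ to each $v$, and glue the paths of $u$ and $v$ up to depth $\sigma(u,v)$. The result is a tree with distances $r(u)+r(v)-2\sigma(u,v)$, and it is exact on pairs containing $o$. Its total error is $2\|\sigma-g\|_1$.

In the second pass, run Theorem~\ref{thm:main} on the table $D'=H-\bar g$ to obtain $U$. Output the tree of $\sigma=\overline{H-U}$. It can be built in $O(n^2)$ time and $O(n)$ space by inserting the paths one at a time.

\paragraph{The cost of one tree.}
Let $T^*$ be an optimal tree metric, with total error $\OPT$. Let
$$\tau(u,v)=\tfrac12\big(T^*(o,u)+T^*(o,v)-T^*(u,v)\big).$$
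This function is tree-like and lies in $[0,\min(T^*(o,u),T^*(o,v))]$. With $\eta=\err_o(T^*)$, we have $\|\tau-g\|_1\le(\OPT+n\eta)/2$ and $\|\bar\tau-\tau\|_1\le n\eta$. Since $\mathbf E[n\eta]=2\,\OPT$, the quantity $X=\|\bar\tau-g\|_1$ has expectation at most $3.5\,\OPT$.

Let $c$ be the constant of Theorem~\ref{thm:main}. The function $H-\bar\tau$ is an ultrametric, and clipping to an interval does not increase distances to points of that interval. Hence
$$\|\sigma-\bar g\|_1\le\|U-D'\|_1\le c\|\bar\tau-\bar g\|_1\le cX,\qquad\|\bar g-g\|_1\le X.$$
By Markov's inequality, the tree has error at most $R=70(c+1)\,\OPT$ with probability at least $0.9-o(1)$.

\paragraph{Choosing among several trees.}
Run $O(\log n)$ independent copies in parallel. With high probability, more than half of the trees have error at most $R$. Compute the $\ell_1$ distances between all pairs of these tree metrics, which takes $\tilde O(n^2)$ time and $\tilde O(n)$ space. Return the tree that is the center of the smallest ball containing more than half of them. This ball has radius at most $2R$ and contains a tree of error at most $R$. The returned tree therefore has error at most $3R\lesssim\OPT$.\qed

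\end{document}
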